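\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\fa}{\mathfrak a}
\newcommand{\kk}{\mathsf k}
\newcommand{\yy}{\mathsf y}
\newcommand{\nb}{\overline\nabla}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
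\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\proofpart}[2]{\par\smallskip\noindent\textbf{Part #1} (#2)\textbf{.}\ }

\title{Contour Dynamics and Subelliptic Regularity\\ of Three-Dimensional Vortex Sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A planar vortex sheet of nonzero strength, without surface tension, is smooth as soon as it is mildly regular, because its equation of motion is elliptic. In three dimensions ellipticity fails along the vortex lines, and rough sheets exist. We prove that a regularity theorem nevertheless holds, under an explicit pointwise condition.

Consider two irrotational incompressible fluids with densities $\rho^\pm>0$, whose interface and one-sided velocities are of class $C^{1,\alpha}$. Let $a$ be the jump of the normal pressure gradient, and let $\ell$ be the component along the vortex lines of the Lie bracket of the two material derivatives. The interface and the velocity traces are $C^\infty$ in space, and in fact of Gevrey class $2$, near every point where either $a<0$, or $\ell\neq0$ and $a$ is not a positive odd multiple of $\sqrt{\rho^+\rho^-}\,|\ell|$. The result is local and requires no smallness. For the linearized equations, none of the excluded values can be admitted, and the Gevrey index cannot in general be lowered. The proof paralinearizes the contour-dynamics kernels directly and reduces the system to a harmonic oscillator.
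\end{abstract}

{\small\tableofcontents}

\section{Presentation of the problem and main results}

In the absence of surface tension, the interface between two ideal fluids is subject to the Kelvin--Helmholtz instability. In the plane this instability has a precise nonlinear expression. The equation of motion is elliptic in space-time wherever the velocity jumps, and Lebeau \cite{Le}, Kamotski and Lebeau \cite{KL} and Wu \cite{Wu} deduced that solutions of limited regularity are smooth or analytic. In three dimensions, a wave whose wave vector points along the vortex lines does not feel the shear. The equation is elliptic at no point and rough solutions exist; see \cite[\S8.1]{BL} and \cite[\S3]{BT}. We know of no regularity theorem in this setting.

In this paper we prove one. The three-dimensional manifold swept out by the interface carries two material derivatives, one for each fluid, and the principal part of the equation is a weighted sum of their squares. When their Lie bracket supplies the missing direction, the equation behaves like a sub-Laplacian on the Heisenberg group. The Rayleigh--Taylor term, which is negligible in the planar theory, perturbs this operator at the critical order. Regularity holds unless its coefficient belongs to the spectrum of a harmonic oscillator.

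To reach this model from a solution of low regularity we use the main idea of Li, Roulley and Scrobogna \cite{LRS}. They paralinearize a contour-dynamics operator inside the integral: Bony's decomposition is applied at each fixed value of the convolution variable, and the symbol is found by freezing the difference quotient of the graph. They apply this to the Cauchy problem with surface tension. We adapt it to $C^{1,\alpha}$ graphs and apply it locally to the ill-posed problem without surface tension.

Let $\cO\subset\R\times\R^3$ be open, with points $(t,\bm x)$, $\bm x=(x,x_3)$. We write $\nabla$ for the gradient in $x\in\R^2$ and $\nabla_{\bm x}$ for the full spatial gradient. A hypersurface $\Gamma$, nowhere tangent to the slices $\{t=\mathrm{const}\}$, divides $\cO$ into two sides $\cO^\pm$. We denote by $\bm n$ the unit normal to the surface $\Gamma(t)$ pointing into $\cO^+$. Given densities $\rho^\pm>0$ and a constant gravity vector $\bm g$, we set $D^\pm:=\partial_t+\bm u^\pm\cdot\nabla_{\bm x}$ and consider
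\begin{equation}\label{eq:euler}
\left\{
\begin{aligned}
&\rho^\pm D^\pm\bm u^\pm=-\nabla_{\bm x}p^\pm+\rho^\pm\bm g&&\text{in }\cO^\pm,\\
&\nabla_{\bm x}\cdot\bm u^\pm=0,\qquad\nabla_{\bm x}\times\bm u^\pm=0&&\text{in }\cO^\pm,\\
&D^\pm\text{ tangent to }\Gamma,\qquad p^+=p^-&&\text{on }\Gamma .
\end{aligned}\right.
\end{equation}
Jumps are written $\jump f:=f^--f^+$. Nothing is assumed outside $\cO$.

\subsection{Functional setting}

\begin{definition}[Classical solution]
A solution of \eqref{eq:euler} is \emph{classical} if, for some $\alpha>0$, the hypersurface $\Gamma$ is of class $C^{1,\alpha}$, the velocities $\bm u^\pm$ are locally $C^{1,\alpha}$ in $(t,\bm x)$ on $\cO^\pm\cup\Gamma$, and $p^\pm$, $\nabla_{\bm x}p^\pm$ are continuous there.
\end{definition}

We may assume $\alpha\le1/2$, and we put $\varepsilon:=\alpha/2$. For functions of $(t,x)\in\R^3$ we denote by $\norm\cdot$ the $L^2$ norm and by $\norm\cdot_s$ the norm of
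\[
H^s:=L^2\big(\R_t;H^s(\R^2_x)\big).
\]
The Sobolev space of order one in all three variables is called $W^{1,2}$. We set $Q_r:=\{|t|<r,\ |x|<r\}$.

Fourier multipliers act in $x$ only. The vector Riesz transform is $R:=\nabla|D|^{-1}$, so that $R\cdot R=-1$. We fix a Littlewood--Paley decomposition $1=\sum_{j\ge0}\Delta_j$, where for $j\geq1$ the symbol of $\Delta_j$ is supported in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$, and we let $S_j:=\sum_{l\le j}\Delta_l$. Bony's decomposition \cite{Bony} reads
\begin{equation}\label{eq:bony}
fg=T_fg+T'_gf,\qquad T_fg:=\sum_{l\ge3}S_{l-3}f\,\Delta_lg,\qquad T'_gf:=\sum_{l\ge0}S_{l+2}g\,\Delta_lf .
\end{equation}
We abbreviate $f_j:=\Delta_jf$ and $\mu:=2^j$, always with $j\ge10$. In identities between dyadic blocks, $O(\mu^{-\sigma})$ stands for a function whose $L^2$ norm is at most $C\mu^{-\sigma}$.

\subsection{Main results}

There are three steps: a local system on the interface, its paradifferential reduction, and the regularity theorem.

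\subsubsection{The local contour-dynamics system}

Fix a classical solution and a point $m\in\Gamma$. After a translation and a spatial rotation, $m=0$ and $\bm n(m)=\bm e_3$. There are $r_*\in(0,1/2)$ and $h_*>0$ such that the closure of $Q_{r_*}\times(-h_*,h_*)$ lies in $\cO$, and in this set $\Gamma$ is a graph
\[
x_3=\eta(t,x),\qquad|\eta|<h_*/2,\qquad\eta(0)=0,\qquad\nabla\eta(0)=0 .
\]
We introduce the traces, the material derivatives and the Taylor coefficient of the graph:
\[
\bm v^\pm=(V^\pm,B^\pm):=\bm u^\pm(t,x,\eta),\qquad X^\pm:=\partial_t+V^\pm\cdot\nabla,\qquad\fa:=\jump{\rho XB}-\jump\rho g_3,\qquad a_0:=\fa(0).
\]
Let $\chi\in C_c^\infty(\R^2)$ equal $1$ on the unit disc. To $\kk\in C^\infty(\mathbb S^1\times\R)$ we associate the graph operator
\begin{equation}\label{eq:K}
\cK_\kk(\eta)f(x):=\int_{\R^2}\frac{\chi(z)}{|z|}\,\kk\big(\hat z,q_z(x)\big)f(x-z)\dd z,\qquad q_z(x):=\frac{\eta(x)-\eta(x-z)}{|z|},\quad\hat z:=\frac z{|z|},
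\end{equation}
in which time is a parameter. We shall need the kernels
\[
\kk_0(\vartheta,q):=\frac1{2\pi\sqrt{1+q^2}},\qquad\kk_i(\vartheta,q):=\frac{\vartheta_i\,q}{2\pi\sqrt{1+q^2}},\quad i=1,2 .
\]

\begin{theorem}[Local contour dynamics]\label{thm:cde}
Let $0<r<r_1\le r_*$. There are $\zeta_1,\zeta_2\in C_c^\infty(Q_{r_1})$, equal to $1$ on $Q_r$, with the following property. After $\eta$ is replaced by $\zeta_1\eta$ and $\bm v^\pm$ by $\zeta_2\bm v^\pm$, one has $X^\pm\eta\in C^1_c(\R^3)$, and on $Q_r$
\begin{align}
X^\pm\eta&=B^\pm,\label{eq:kin}\\
\jump{\rho XV}+\fa\nabla\eta&=\jump\rho(g_1,g_2),\label{eq:mom}\\
\curl V^\pm&=\partial_1\eta\,\partial_2B^\pm-\partial_2\eta\,\partial_1B^\pm,\label{eq:curl}\\
\pm B^\pm&=\cK_{\kk_0}(\eta)\dive V^\pm-\sum_{i=1,2}\cK_{\kk_i}(\eta)\partial_iB^\pm+F^\pm(t,x,\eta).\label{eq:green}
\end{align}
The functions $F^\pm(t,x,x_3)$ are compactly supported, and all their derivatives in $(x,x_3)$ are bounded.
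\end{theorem}

\subsubsection{Paradifferential reduction}

The operators \eqref{eq:K} are localized subcritical graph operators in the terminology of \cite{LRS}. The theorems of that paper concern small graphs in a Sobolev space of high order. We need the following version at low regularity.

\begin{theorem}[Paralinearization on $C^{1,\alpha}$ graphs]\label{thm:kernel}
Let $s\ge1/2$, $\eta\in C_c^{1,\alpha}(\R^3)\cap H^{s+1/2}$ and $f\in C_c(\R^3)\cap H^{s-1}$. Then
\[
\Delta_j\cK_\kk(\eta)f=\sigma_\kk(\nabla\eta,D)f_j+O(\mu^{-s-\varepsilon}),\qquad\sigma_\kk(P,\xi):=\int_{\R^2}\frac{\chi(z)}{|z|}\,\kk(\hat z,P\cdot\hat z)e^{-\ii z\cdot\xi}\dd z .
\]
Here $\sigma_\kk(\nabla\eta,D)f_j$ means $\sigma_\kk(P,D)f_j$ evaluated at $P=\nabla\eta(t,x)$.
\end{theorem}

\begin{theorem}[Dyadic form of the system]\label{thm:reduction}
In Theorem \ref{thm:cde}, suppose that before truncation
\[
\omega:=\sup_{Q_{r_1}}\big(|\nabla\eta|+|\fa-a_0|\big)\le1,
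\]
and that after truncation $\eta\in H^{s+1/2}$ and $\bm v^\pm\in H^s$ for some $s\ge1/2$. Let $\zeta\in C_c^\infty(Q_r)$ and set
\[
W^\pm:=V^\pm+T_{\nabla\eta}B^\pm,\qquad E_j:=\mu^{1/2}\norm{\zeta\eta_j}+\sum_\pm\|\zeta\bm v_j^\pm\| .
\]
Call a sequence $G^{(j)}$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\|\zeta G^{(j)}\|\le C_0\,\omega E_j+C\mu^{-s-\varepsilon},
\end{equation}
where $C_0$ is an absolute constant and $C$ is independent of $j$. Then the sequences
\begin{equation}\label{eq:dyadic}
X^\pm\eta_j-B_j^\pm,\qquad W_j^\pm-V_j^\pm,\qquad V_j^\pm\pm RB_j^\pm,\qquad\mu^{-1/2}\big(\jump{\rho XW_j}+a_0\nabla\eta_j\big)
\end{equation}
are admissible.
\end{theorem}

\subsubsection{Regularity}

On $\Gamma$ we define the velocity jump, the Rayleigh--Taylor coefficient, and the vector representing the bracket $[D^+,D^-]$:
\[
\bm w:=\bm u^+-\bm u^-,\qquad a:=\bm n\cdot\nabla_{\bm x}(p^+-p^-),\qquad\bm Z:=D^+\bm u^--D^-\bm u^+ .
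\]
For fluids at rest, $a>0$ means that the heavier one lies below. Where $\bm w\ne0$, the unit vector $\bm e:=\bm n\times\bm w/|\bm w|$ is tangent to the vortex lines, and we set
\[
\ell:=\bm e\cdot\bm Z .
\]
Where $\bm w=0$ we set $\ell:=0$. Finally, let
\[
\Lambda(\beta):=\{(2k+1)|\beta|:k=0,1,2,\dots\}\quad\text{for }\beta\ne0,\qquad\Lambda(0):=[0,\infty).
\]

\begin{definition}[Resonant points]\label{def:res}
A point of $\Gamma$ is \emph{resonant} if $a\in\Lambda\big(\sqrt{\rho^+\rho^-}\,\ell\big)$ at that point.
\end{definition}

The nonresonant points form an open subset of $\Gamma$.

\begin{theorem}[Gevrey regularity]\label{thm:main}
Let $m$ be a nonresonant point of a classical solution of \eqref{eq:euler}. In the coordinates introduced above there are $r,C>0$ such that $\eta$ and $\bm v^\pm$ are $C^\infty$ in $x$ on $Q_r$, and
\[
\sup_{Q_r}\big(|\partial_x^\gamma\eta|+|\partial_x^\gamma\bm v^+|+|\partial_x^\gamma\bm v^-|\big)\le C^{|\gamma|+1}(|\gamma|!)^2\qquad\text{for all }\gamma\in\mathbb N^2 .
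\]
\end{theorem}

For a vortex sheet in a single fluid, the criterion involves only the instantaneous mean strain $\bm S:=\frac12\nabla_{\bm x}(\bm u^++\bm u^-)$.

\begin{cor}[Equal densities]\label{cor:KH}
Let $\rho^+=\rho^-$. A point with $\bm w\ne0$ is nonresonant if and only if
\begin{equation}\label{eq:KH}
-\bm n\cdot\bm S\bm w\notin\Lambda(\bm e\cdot\bm S\bm w).
\end{equation}
Suppose that Cauchy data satisfy \eqref{eq:KH} at a point near which the surface or a velocity trace is not of Gevrey class $2$. Then no classical solution takes these data on an open time interval containing the initial time, even locally.
\end{cor}

\begin{rem}[An example]
The flat sheet with velocity potentials $\pm x_1+x_1x_2$ has $\bm n\cdot\bm S\bm w=0$ and $\bm e\cdot\bm S\bm w\ne0$, so \eqref{eq:KH} holds. It still holds at the origin if we add $\pm\varphi(x,\pm x_3)$ to the potentials, where $\varphi$ is the harmonic extension of a small function in $C_c^\infty(\R^2)$. Thus Corollary \ref{cor:KH} also excludes $C^\infty$ data.
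\end{rem}

\begin{rem}[Scope of the theorem]\leavevmode
\begin{enumerate}
\item Some hypothesis is necessary. For $\bm g=0$, the fields $\bm u^+=\bm e_1$, $\bm u^-=0$, $p^\pm=0$ solve \eqref{eq:euler} with any $C^{1,\alpha}$ interface $x_3=\eta(x_2)$; compare \cite{BT}. Here $a=\ell=0$.
\item Proposition \ref{prop:linear} shows that every resonant value obstructs regularity for the linearized equations, and that for them the Gevrey index $2$ is optimal. For the nonlinear equations we do not prove sharpness beyond item 1. We also do not decide whether the interface is analytic at nonresonant points with $\ell\ne0$.
\item A local theorem cannot give smoothness in time. For equal densities, the motion $\bm x\mapsto\bm x+\bm c(t)$ with $\bm c\in C^{2,\alpha}$ maps classical solutions to classical solutions, after a change of pressure, and preserves \eqref{eq:KH}.
\item We assume one more derivative of the velocity than the planar theorems do. It is needed to define $a$ and $\ell$.
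\end{enumerate}
\end{rem}

\subsection{Ideas of the proof}

\paragraph{From the Euler system to dyadic equations.}
We work with the Cartesian components of the velocity on the sheet. The only nonlocal relation among them is \eqref{eq:green}, whose kernels are weakly singular after one radial integration by parts. The natural energy gives $\eta$ half a derivative more than $\bm v^\pm$. With this weighting, the branch of Bony's decomposition in which the high frequency falls on the kernel is negligible. The other branch gives a Riesz transform. The coefficient $\fa$ has to be kept exactly, and we read it from the local equation \eqref{eq:mom}.

\paragraph{The harmonic oscillator.}
If the quantities in \eqref{eq:dyadic} vanished, we would have
\begin{equation}\label{eq:model}
-\rho^+(X^+)^2\eta_j-\rho^-(X^-)^2\eta_j=a_0|D|\eta_j .
\end{equation}
The left side is elliptic unless the frequency $\xi$ is orthogonal to $\bm w$. Near such a frequency, and on space-time boxes of side about $\mu^{-1/2}$, the operators $X^\pm$ act as a canonical pair with commutator $\pm\ii\ell|\xi|$. The left side of \eqref{eq:model} then has spectrum $|\xi|\Lambda(\sqrt{\rho^+\rho^-}\,\ell)$. Nonresonance gives an estimate with no loss in the energy $E_j$, and the gain $\mu^{-\varepsilon}$ in \eqref{eq:adm} can be iterated.

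\paragraph{The Gevrey bound.}
Once the solution is smooth, we apply the same estimate to its derivatives on nested cylinders. A cutoff of width $\delta$ costs $\delta^{-1}$ for each half derivative, which accounts for the index $2$.

\subsection{Previous results}

\subsubsection{Planar interfaces}
Analytic solutions exist for a short time, in two and three dimensions, by the work of Sulem, Sulem, Bardos and Frisch \cite{SSBF} and of Sulem and Sulem \cite{SS}. Duchon and Robert \cite{DR} and Caflisch and Orellana \cite{CO} constructed planar solutions that pass between analytic and singular states, and Ebin \cite{Eb} proved ill-posedness. Lebeau \cite{Le} showed that $C^{1,\alpha}$ vortex sheets with nonvanishing H\"older strength are analytic. Kamotski and Lebeau \cite{KL} treated different densities, obtaining smoothness under local hypotheses and analyticity under global ones. Wu \cite{Wu} lowered the threshold to a class of chord-arc curves.

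\subsubsection{Three-dimensional interfaces}
Bardos and Titi \cite{BT} and Bardos and Lannes \cite{BL} explain why the elliptic argument stops in three dimensions, and \cite{BT} exhibits singular sheets that persist. It is also observed in \cite{BL} that the flat linearized equation without shear is hypoelliptic when the heavier fluid is on top. This is the constant-coefficient prototype of our case $a<0$. Recent work on three-dimensional sheets without surface tension, such as the desingularization theorem of Enciso, Fern\'andez and Meyer \cite{EFM}, takes analyticity as a hypothesis.

The kernel method of \cite{LRS} grew out of \cite{BCGS,MRS}. For one fluid, Alazard and M\'etivier \cite{AM} used paralinearization to prove smoothness of steady three-dimensional diamond waves under a Diophantine condition. The unknown $V+T_{\nabla\eta}B$ and the use of identity \eqref{eq:DN} come from Alazard, Burq and Zuily \cite{ABZ}. The accelerating flat flows of Section \ref{sec:linear} are of the type studied by Thorpe \cite{Th}.

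\subsubsection{Operators with double characteristics}
For linear operators with smooth coefficients, the role of brackets is due to H\"ormander \cite{H67}. Discrete exceptional values of a first-order coefficient appear in Folland and Stein \cite{FS}, Boutet de Monvel \cite{BdM} and H\"ormander \cite{H75}. Proposition \ref{prop:sub} follows the localization method of that theory \cite[Chapter 22]{H85}. We prove it in full because we have a system with $C^1$ coefficients. Nonlinear subelliptic equations have been studied by Xu \cite{Xu} and, with vector fields that depend on the solution, by Citti, Lanconelli and Montanari \cite{CLM}. The link between subelliptic estimates and Gevrey classes goes back to Derridj and Zuily \cite{DZ}, and our induction on derivatives follows Friedman \cite{Fr}.

\subsection{Structure of the paper}
Section \ref{sec:cde} proves Theorem \ref{thm:cde}. Section \ref{sec:linear} treats the linearized examples and is not used afterwards. Section \ref{sec:tools} collects tools, and Section \ref{sec:para} proves Theorems \ref{thm:kernel} and \ref{thm:reduction}. Section \ref{sec:sub} proves the subelliptic estimate and smoothness. Section \ref{sec:gevrey} completes the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:KH}.

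\section{Recasting the Euler system on the interface}\label{sec:cde}

\begin{proof}[Proof of Theorem \ref{thm:cde}]
Fix $r'\in(r,r_1)$. Choose $\zeta_1=1$ on $Q_{r'}$ and $\zeta_2=1$ on $\supp\zeta_1$.

\proofpart1{The local equations}
Tangency of $D^\pm$ to the graph is \eqref{eq:kin}, and it implies that $D^\pm$ acts on traces as $X^\pm$. In terms of the original unknowns, $X^\pm(\zeta_1\eta)=\zeta_1B^\pm+\eta X^\pm\zeta_1$, which belongs to $C_c^1$.

Let $\bm\nu:=(-\nabla\eta,1)$. The Euler equations give $\jump{\rho(X\bm v-\bm g)}=\nabla_{\bm x}(p^+-p^-)$ on $\Gamma$. This vector is normal to $\Gamma(t)$ because $p^+=p^-$ there, and its third component is $\fa$. Hence it equals $\fa\bm\nu$. This proves \eqref{eq:mom} and shows that
\begin{equation}\label{eq:a0}
a_0=a(m).
\end{equation}
The chain rule $\partial_i\bm v=\partial_i\bm u+\partial_i\eta\,\partial_3\bm u$, together with the fact that $\nabla_{\bm x}\bm u$ is symmetric and trace-free, gives \eqref{eq:curl} and
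\begin{equation}\label{eq:DN}
\bm\nu\cdot\nabla_{\bm x}u_3^\pm=-\dive V^\pm\qquad\text{on }\Gamma .
\end{equation}

\proofpart2{Green's formula}
Fix $|t|<r$. Apply Green's representation formula to the harmonic function $u_3^\pm$ in the part of $\{|x|<r',\ |x_3|<h_*\}$ occupied by its fluid, at a boundary point $(x,\eta(x))$ with $|x|<r$. The lateral and horizontal faces contribute a smooth function of the evaluation point, with bounds uniform in $t$. The same is true of the terms that we add by extending the integrals over the graph to all of $\R^2$, with the truncated unknowns. By \eqref{eq:DN}, and with $\langle q\rangle:=\sqrt{1+q^2}$, we obtain
\begin{equation}\label{eq:green0}
\pm B^\pm(x)=\frac1{2\pi}\int\frac{\dive V^\pm(x-z)}{|z|\langle q_z\rangle}\dd z+\frac1{2\pi}\int\frac{|z|q_z-z\cdot\nabla\eta(x-z)}{|z|^3\langle q_z\rangle^3}B^\pm(x-z)\dd z+F^\pm(t,x,\eta).
\end{equation}
Multiplying $F^\pm$ by a cutoff makes it compactly supported.

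Write $z=\varrho\vartheta$ with $|\vartheta|=1$. Then $\varrho^2\partial_\varrho q_z=z\cdot\nabla\eta(x-z)-|z|q_z=O(\varrho^{1+\alpha})$. The second integral in \eqref{eq:green0} therefore equals
\[
-\int_{\mathbb S^1}\!\int_0^\infty\partial_\varrho\Big(\frac{q_z}{\langle q_z\rangle}\Big)B^\pm(x-z)\dd\varrho\dd\vartheta=-\int_{\mathbb S^1}\!\int_0^\infty\frac{q_z}{\langle q_z\rangle}\,\vartheta\cdot\nabla B^\pm(x-z)\dd\varrho\dd\vartheta .
\]
The boundary term at $\varrho=0$ vanishes, since $q_z\to\vartheta\cdot\nabla\eta(x)$ is odd in $\vartheta$. Only $|z|\le2r_*<1$ contributes, so the factor $\chi(z)$ can be inserted. This gives \eqref{eq:green}.
\end{proof}

\section{Linearization at flat accelerating states}\label{sec:linear}

Let $\rho^+\ne\rho^-$, $\bm g=g_3\bm e_3$ and $G\in\R^2$. The formulas
\begin{equation}\label{eq:flat}
\eta=0,\qquad\bm u^\pm=(V^\pm(t),0),\qquad V^\pm(t)=V^\pm(0)+tG/\rho^\pm,\qquad p^\pm=-G\cdot x+\rho^\pm g_3x_3
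\end{equation}
define a solution of \eqref{eq:euler}. For this solution $a=(\rho^+-\rho^-)g_3$, $\bm Z=(\jump{1/\rho}G,0)$ and $\bm w(t)=\bm w(0)-t\bm Z$. In particular, every pair $(a,\ell)$ occurs at the origin for suitable parameters.

\begin{prop}[Sharpness for the linearized equations]\label{prop:linear}
Consider the linearization of \eqref{eq:euler} at \eqref{eq:flat}, and let $h$ denote the perturbation of $\eta$.
\begin{enumerate}
\item If the origin is resonant, then for every $L$ there is a solution of class $C^L$ such that in no neighbourhood of the origin are all $x$-derivatives of $h$ bounded.
\item If $\ell=0$ and $a<0$ at the origin, there is a smooth solution near the origin such that $h(0,\cdot)$ belongs to no Gevrey class of index less than $2$.
\end{enumerate}
\end{prop}

\begin{proof}
An irrotational, divergence-free perturbation that decays away from the interface has trace $(\mp Rb^\pm,b^\pm)$. The linearizations of \eqref{eq:kin} and \eqref{eq:mom} are then equivalent to
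\[
b^\pm=X^\pm h,\qquad\sum_\pm\rho^\pm(X^\pm)^2h+a|D|h=0 .
\]
Choose a unit vector $e\in\R^2$ with $(e,0)\cdot\bm w(0)=0$ and $(e,0)\cdot\bm Z=\ell$. Let $\bar\rho:=\rho^++\rho^-$ and $c(t):=\bar\rho^{-1}\int_0^t(\rho^+V^++\rho^-V^-)$. Substitution shows that
\[
h^{(N)}:=F(\sqrt N\,t)\cos\big(Ne\cdot(x-c(t))\big)
\]
is a solution for every $N>0$ provided that
\[
-\bar\rho F''(\tau)+\bar\rho^{-1}\rho^+\rho^-\ell^2\tau^2F(\tau)=aF(\tau).
\]

In the resonant case this equation has a solution $F\not\equiv0$ that is bounded with all its derivatives. It is a rescaled Hermite function if $\ell\ne0$, and $\cos(\tau\sqrt{a/\bar\rho})$ if $\ell=0$. The series $h:=\sum_{N\in2^{\mathbb N}}N^{-L-3}h^{(N)}$ and the associated velocities are of class $C^L$. Choose $\tau_0$ with $F(\tau_0)\ne0$, and a bump function $\varphi$ with small support and nonzero integral. At time $\tau_0/\sqrt N$, the Fourier transform of $\varphi h$ at $Ne$ has modulus comparable to $N^{-L-3}$, since the other modes contribute $O(N^{-\infty})$. This proves item 1.

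For item 2 take $F(\tau)=\cosh(\tau\sqrt{|a|/\bar\rho})$ and $h:=\sum_{N\ge1}e^{-\sqrt N}h^{(N)}$, which is smooth for small $|t|$. The term $N=(4k)^2$ shows that $|(e\cdot\nabla)^{2k}h(0)|\ge(4k)^{4k}\exp(-4k)$.
\end{proof}

\section{Paradifferential toolkit}\label{sec:tools}

For $0\le\beta\le1$, let $|f|_\beta$ be the supremum in $t$ of the $C^{0,\beta}(\R^2)$ norm of $f(t,\cdot)$. For $\beta=0$ this is the $L^\infty$ norm, and for $\beta=1$ the Lipschitz norm.

\begin{lemma}[Dyadic multipliers]\label{lem:mult}
Let $\varphi\in C_c^\infty(\R^2)$, $\varphi_\mu:=\varphi(D/\mu)$, $\zeta\in C_c^\infty(\R^3)$, $p\in\{2,\infty\}$ and $N\geq0$.
\begin{enumerate}
\item[(i)] $\|[\varphi_\mu,f]g\|_{L^p}\lesssim\mu^{-\beta}|f|_\beta\|g\|_{L^p}$.
\item[(ii)] $\|[\varphi_\mu,V\cdot\nabla]g\|_{L^p}\lesssim|V|_1\|g\|_{L^p}$.
\item[(iii)] On a set at distance at least $\delta>0$ from $\supp g$, the $L^p$ norm of $\varphi_\mu g$ is at most $C_{N,\delta}\,\mu^{-N}\|g\|_{L^p}$.
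\item[(iv)] If $\varphi=1$ near $\{1/2\le|\xi|\le2\}$, then $(1-\varphi_\mu)\zeta\Delta_j$ has norm $O(\mu^{-N})$ from $L^2$ to $H^N$, and from $W^{1,2}$ to itself.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel of $\varphi_\mu$ is $K_\mu=\mu^2K(\mu\,\cdot)$, with $K$ a Schwartz function. This gives (i) and (iii). After an integration by parts, the commutator in (ii) has kernel
\[
\nabla K_\mu(x-x')\cdot\big(V(x')-V(x)\big)-K_\mu(x-x')\dive V(x'),
\]
and Young's inequality applies. Item (iv) follows from the rapid decay of the Fourier transforms of $\zeta$ and $\partial_t\zeta$.
\end{proof}

\begin{lemma}[Dyadic blocks of paraproducts]\label{lem:para}
For every $\sigma\in\R$,
\[
\norm{\Delta_jT_fg-fg_j}\lesssim\mu^{-\sigma-\beta}|f|_\beta\norm g_\sigma .
\]
If $\sigma+\beta>0$, the same bound holds with $T'_f$ in place of $T_f$.
\end{lemma}

\begin{proof}
We have
\[
\Delta_jT_fg-fg_j=\sum_{|l-j|\le4}\Big([\Delta_j,S_{l-3}f]\Delta_lg+(S_{l-3}f-f)\Delta_j\Delta_lg\Big).
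\]
Use Lemma \ref{lem:mult}(i) and $\|S_lf-f\|_{L^\infty}\lesssim2^{-l\beta}|f|_\beta$. The difference $\Delta_j(T'_f-T_f)g$ is a sum of terms $\Delta_j(\Delta_{l'}f\,\Delta_lg)$ with $|l-l'|\le2$ and $l\ge j-5$. Each has norm at most $C2^{-l(\sigma+\beta)}|f|_\beta\norm g_\sigma$.
\end{proof}

We also use two classical estimates \cite[Chapter 2]{BCD}, at fixed time. The first is Moser's inequality: if $G$ is smooth, $G(0)=0$ and $\sigma>0$, then
\begin{equation}\label{eq:moser}
\norm{G(f)}_\sigma\le C\big(\|f\|_{L^\infty}\big)\norm f_\sigma .
\end{equation}
Here $f$ may be vector-valued. Treating a truncation of $x$ as a further argument, we see that $F^\pm(t,x,\eta)\in H^\sigma$ whenever $\eta\in H^\sigma\cap L^\infty$. The second is the commutator estimate
\begin{equation}\label{eq:comm}
\sum_j2^{2j\sigma}\norm{[\Delta_j,V\cdot\nabla]f}^2\lesssim\norm f_\sigma^2,\qquad\sigma\in\{0,1/2\},
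\end{equation}
for compactly supported $V$ with bounded $x$-derivatives of all orders.

\begin{lemma}[Frozen symbols]\label{lem:symbol}
Let $\varphi\in C_c^\infty(\R^2\setminus\{0\})$. For $P$ in a bounded set, the convolution kernel $M(P,z)$ of $\sigma_\kk(P,D)\varphi_\mu$ satisfies
\begin{equation}\label{eq:M}
|M(P,z)|+|\partial_PM(P,z)|\lesssim\mu(1+\mu|z|)^{-4}.
\end{equation}
Moreover $\sigma_{\kk_1}(0,\xi)=\sigma_{\kk_2}(0,\xi)=0$, and $\sigma_{\kk_0}(0,\xi)-|\xi|^{-1}$ decays rapidly at infinity.
\end{lemma}

\begin{proof}
Decompose the integral that defines $\sigma_\kk$ dyadically in $z$. The piece $|z|\sim\varrho$ contributes at most $C\varrho^{1+|\gamma|}(1+\varrho|\xi|)^{-N}$ to $\partial_\xi^\gamma\sigma_\kk$ and to $\partial_P\partial_\xi^\gamma\sigma_\kk$. The sum over $\varrho$ is $O(|\xi|^{-1-|\gamma|})$, which implies \eqref{eq:M}. For the last assertion, $(2\pi|z|)^{-1}$ is the kernel of $|D|^{-1}$, and the derivatives of $(1-\chi(z))|z|^{-1}$ of order at least two are integrable.
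\end{proof}

\section{Paralinearization}\label{sec:para}

\subsection{Graph operators}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
Put $c_z:=\kk(\hat z,q_z)$ and $\tau_zf:=f(\cdot-z)$. As in \cite{LRS}, we decompose before integrating:
\[
c_z\,\tau_zf=T'_{\tau_zf}c_z+T_{c_z-c_z^0}\tau_zf+T_{c_z^0}\tau_zf,\qquad c_z^0:=\kk(\hat z,\nabla\eta\cdot\hat z).
\]
We apply $\Delta_j$ and integrate each term against $\chi(z)|z|^{-1}\dd z$. Fix $\varphi\in C_c^\infty(\R^2\setminus\{0\})$ such that $\varphi_\mu\Delta_l=\Delta_l$ for $|l-j|\le4$, and let $K_\mu$ be the kernel of $\varphi_\mu$.

\proofpart1{The transported contribution}
The functions $q_z$ are uniformly bounded, and $\norm{q_z}_{s+1/4}\lesssim|z|^{-3/4}\norm\eta_{s+1/2}$. By \eqref{eq:moser}, $c_z-\kk(\hat z,0)$ satisfies the same bound. The constant $\kk(\hat z,0)$ contributes only low frequencies to $T'_{\tau_zf}c_z$. Lemma \ref{lem:para} with $\beta=0$ therefore gives
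\[
\|\Delta_jT'_{\tau_zf}c_z\|\lesssim\mu^{-s-1/4}|z|^{-3/4}.
\]
Since $|z|^{-7/4}$ is locally integrable and $\varepsilon\le1/4$, this contribution is $O(\mu^{-s-\varepsilon})$.

\proofpart2{Freezing the difference quotient}
Let $A(t,x,z):=\chi(z)|z|^{-1}(c_z-c_z^0)(t,x)$. We claim that
\begin{equation}\label{eq:A}
\int\sup_{t,x}\big|\big(A(t,x,\cdot)*K_\mu\big)(z)\big|\dd z\lesssim\mu^{-1-\varepsilon}.
\end{equation}
Write $d_z:=q_z-\nabla\eta\cdot\hat z$. The function $|z|d_z$ vanishes at $z=0$, and its gradient in $z$ is $\nabla\eta(x-z)-\nabla\eta(x)$. Hence $z\mapsto d_{\varrho z}$ has $C^{1,\alpha}$ norm $O(\varrho^\alpha)$ on $\{1/2\le|z|\le2\}$, uniformly in $(t,x)$. For $\varrho\lesssim1$ the same holds for
\[
c_z-c_z^0=d_z\int_0^1\partial_q\kk(\hat z,\nabla\eta\cdot\hat z+\theta d_z)\dd\theta .
\]
Split $A=\sum_\varrho A_\varrho$ by a smooth dyadic partition in $z$, with $A_\varrho$ supported in $\{\varrho/2\le|z|\le2\varrho\}$ and $\varrho\lesssim1$. By scaling, the $\varepsilon$-H\"older seminorm of $\nabla_zA_\varrho$ is $O(\varrho^{\alpha-\varepsilon-2})$. Thus
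\[
|A_\varrho(z-z')-A_\varrho(z)+z'\cdot\nabla_zA_\varrho(z)|\lesssim\varrho^{\alpha-\varepsilon-2}|z'|^{1+\varepsilon}\big(\mathbf 1_{|z|\le2\varrho}+\mathbf 1_{|z-z'|\le2\varrho}\big).
\]
All moments of $K_\mu$ vanish, so $A_\varrho$ contributes at most $C\varrho^{\alpha-\varepsilon}\mu^{-1-\varepsilon}$ to \eqref{eq:A}. Summing over $\varrho$ proves the claim.

The contribution of $T_{c_z-c_z^0}\tau_zf$ equals
\[
\Delta_j\sum_{|l-j|\le4}\int S_{l-3}(A*K_\mu)(t,x,z)\,\Delta_lf(t,x-z)\dd z,
\]
where $S_{l-3}$ acts in $x$ and the convolution is in $z$. By \eqref{eq:A} and Minkowski's inequality, its norm is at most $C\mu^{-1-\varepsilon}\mu^{1-s}$.

\proofpart3{The principal contribution}
Inserting $K_\mu$ in the same way, the contribution of $T_{c_z^0}\tau_zf$ becomes
\[
\int\Delta_jT_{M(\nabla\eta,z)}\tau_zf\dd z,
\]
with $M$ as in Lemma \ref{lem:symbol}. By \eqref{eq:M}, $\int|M(\nabla\eta,z)|_\alpha\dd z\lesssim\mu^{-1}$. By Lemma \ref{lem:para}, this contribution equals
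\[
\int M(\nabla\eta,z)\,\tau_zf_j\dd z+O(\mu^{-s-\alpha})=\sigma_\kk(\nabla\eta,D)f_j+O(\mu^{-s-\alpha}).\qedhere
\]
\end{proof}

\subsection{The contour-dynamics system}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
The two sides of each equation in Theorem \ref{thm:cde} are bounded on $\R^3$ and agree near $\supp\zeta$. By Lemma \ref{lem:mult}(iii), we may apply $\zeta\Delta_j$ to these equations with an error $O(\mu^{-N})$ for every $N$. By Lemma \ref{lem:mult}(i),
\begin{equation}\label{eq:zeta}
\norm{\zeta\varphi_\mu G}\le\|\varphi\|_{L^\infty}\norm{\zeta G}+C\mu^{-1}\norm G .
\end{equation}
In particular, a fixed multiplier $\varphi_\mu$ preserves the admissibility of sequences that are $O(\mu^{-s})$. We omit the superscript $\pm$ when it plays no role.

\proofpart1{The kinematic equation}
Write $V\cdot\nabla\eta=T'_V\cdot\nabla\eta+T_{\nabla\eta}\cdot V$. Lemma \ref{lem:para}, with $\beta=1$ for the first term and $\beta=\alpha$ for the second, gives
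\[
\Delta_j(X\eta-B)=X\eta_j-B_j+\nabla\eta\cdot V_j+O(\mu^{-s-\alpha}).
\]
It also gives $W_j-V_j=B_j\nabla\eta+O(\mu^{-s-\alpha})$. Since $|\nabla\eta|\le\omega$ on $\supp\zeta$, the first two sequences in \eqref{eq:dyadic} are admissible.

\proofpart2{The Riesz relation}
Let $v$ be a component of $\bm v$. Apply Lemma \ref{lem:symbol} with a function $\varphi$ equal to $\ii\xi_i$ on $\{1/2\le|\xi|\le2\}$. On $\supp\zeta$ we get
\[
\big|\big(\sigma_\kk(\nabla\eta,D)-\sigma_\kk(0,D)\big)\partial_iv_j\big|\le C_0\,\omega\int\frac{\mu^2}{(1+\mu|z|)^4}\,|v_j(x-z)|\dd z
\]
for $\kk=\kk_0,\kk_1,\kk_2$. As $|\zeta(x)|\le|\zeta(x-z)|+C|z|$, this difference is admissible. Moreover $\Delta_j[F(t,x,\eta)]=O(\mu^{-s-1/2})$. Applying Theorem \ref{thm:kernel} to \eqref{eq:green}, we conclude that $\pm B_j^\pm-R\cdot V_j^\pm$ is admissible.

In \eqref{eq:curl}, write each product as $T_{\partial\eta}\partial B+T'_{\partial B}\partial\eta$. By Lemma \ref{lem:para} with $\beta=\alpha$, its dyadic block is
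\[
\partial\eta\,\partial B_j+O(\mu^{1-s-\alpha})+O(\mu^{1/2-s}).
\]
By \eqref{eq:zeta}, $\mu^{-1}\curl V_j$ is admissible, and hence so is $R^\perp\cdot V_j=|D|^{-1}\curl V_j$. The identity $V_j=-R(R\cdot V_j)-R^\perp(R^\perp\cdot V_j)$ and \eqref{eq:zeta} now show that $V_j^\pm\pm RB_j^\pm$ is admissible.

\proofpart3{The momentum equation}
For a component $v$ of $\bm v$, write $V\cdot\nabla v=T'_V\cdot\nabla v+T_{\nabla v}\cdot V$. Lemma \ref{lem:para}, with $\beta=1$ and $\beta=0$ respectively, gives
\begin{equation}\label{eq:DX}
\Delta_jXv=Xv_j+O(\mu^{-s}).
\end{equation}
Next, write $\fa\nabla\eta=T'_\fa\nabla\eta+T_{\nabla\eta}\fa$. Since $\fa$ is bounded and $\alpha$-H\"older,
\[
\Delta_jT'_\fa\nabla\eta=\fa\nabla\eta_j+O(\mu^{1/2-s-\alpha}).
\]
The other term equals $\jump{\rho T_{\nabla\eta}XB}$, and we move $X$ to the outside. The distribution $X\partial_i\eta=\partial_i(X\eta)-\partial_iV\cdot\nabla\eta$ is a bounded function, because $X\eta\in C_c^1$. By Lemma \ref{lem:mult}(ii), the functions $XS_l\nabla\eta$ are bounded uniformly in $l$. Using \eqref{eq:DX}, then this bound, and then Lemma \ref{lem:mult}(ii) again, we obtain
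\begin{align*}
\Delta_jT_{\nabla\eta}XB&=\sum_{|l-j|\le4}\Delta_j\big(S_{l-3}\nabla\eta\;X\Delta_lB\big)+O(\mu^{-s})\\
&=\sum_{|l-j|\le4}\Delta_jX\big(S_{l-3}\nabla\eta\;\Delta_lB\big)+O(\mu^{-s})=X\Delta_jT_{\nabla\eta}B+O(\mu^{-s}).
\end{align*}
Therefore \eqref{eq:mom} yields $\zeta(\jump{\rho XW_j}+\fa\nabla\eta_j)=O(\mu^{1/2-s-\alpha})$. Finally, $\mu^{-1/2}(\fa-a_0)\nabla\eta_j$ is admissible by \eqref{eq:zeta}.
\end{proof}

\section{Subelliptic estimate and smoothness}\label{sec:sub}

From now on the point $m=0$ is nonresonant.

\subsection{The model system}

\begin{lemma}\label{lem:model}
For $i=1,2$, let $P_i=-\ii\,e_i\cdot\nabla_\yy+l_i(\yy)$ act on functions of $\yy\in\R^3$, where $e_i\in\R^3$ and $l_i$ is real and affine. Define $\beta\in\R$ by $[P_1,P_2]=\ii\beta$. Let $c\in\R$ satisfy $\dist(c,\Lambda(\beta))\ge d_0>0$. Then, for compactly supported $h,b_1,b_2\in W^{1,2}$,
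\[
\norm h\le C(d_0,|c|)\Big(\sum_i\norm{P_ih-b_i}+\Big\|\sum_iP_ib_i-ch\Big\|\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal H\ge0$ be the Friedrichs extension of $P_1^2+P_2^2$ from the Schwartz space. If $\beta\ne0$, the symbols of $|\beta|^{-1/2}P_1$ and $\pm|\beta|^{-1/2}P_2$ can be completed to affine symplectic coordinates. An affine symplectic change of Weyl symbols is induced by a unitary operator that preserves the Schwartz space \cite[Theorem 18.5.9]{H85}. Hence $\mathcal H$ is unitarily equivalent to $|\beta|(-\partial_{\yy_1}^2+\yy_1^2)$. In all cases the spectrum of $\mathcal H$ is contained in $\Lambda(\beta)$.

Let $f_i:=P_ih-b_i$ and $g:=\sum_iP_ib_i-ch$. For $\psi$ in the form domain of $\mathcal H$,
\[
\sum_i\langle P_ih,P_i\psi\rangle-c\langle h,\psi\rangle=\sum_i\langle f_i,P_i\psi\rangle+\langle g,\psi\rangle .
\]
Take $\psi=(\mathcal H-c)^{-1}h$. The left side is then $\norm h^2$, while $\norm\psi\le\norm h/d_0$ and $\sum_i\norm{P_i\psi}^2=\langle h,\psi\rangle+c\norm\psi^2$.
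\end{proof}

\subsection{The estimate at a fixed frequency}

\begin{prop}[Subelliptic estimate]\label{prop:sub}
Extend $V^\pm$ from a neighbourhood of the origin to elements of $C_c^1(\R^3)$. There are $\delta_0,j_0,C>0$ with the following property. Let $j\ge j_0$, and let the scalars $h,b^\pm$ and the two-vectors $W^\pm$ belong to $W^{1,2}$ and have spatial frequencies in $\{\mu/4\le|\xi|\le4\mu\}$. Then $\mathcal U:=(\mu^{1/2}h,W^+,W^-,b^+,b^-)$ satisfies
\begin{equation}\label{eq:sub}
\begin{aligned}
\norm{\mathcal U}\le C\Big(&\sum_\pm\norm{X^\pm h-b^\pm}+\sum_\pm\norm{W^\pm\pm Rb^\pm}\\
&+\mu^{-1/2}\norm{\jump{\rho XW}+a_0\nabla h}+\norm{\mathcal U}_{L^2(\R^3\setminus Q_{\delta_0})}\Big).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence along which $\mu\to\infty$, $\delta_0\to0$, $\norm{\mathcal U}=1$, and every term in the parentheses in \eqref{eq:sub} tends to zero. We suppress the index of the sequence. We rename $\mu^{1/2}h$ as $h$ and put $Y^\pm:=\mu^{-1/2}X^\pm$.

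\proofpart1{Reduction to scalar unknowns}
Replace $b^\pm$ by $\pm R\cdot W^\pm$, which changes it by $o(1)$. Apply $-R\cdot$ to the third term in \eqref{eq:sub}, where $R$ is understood as a multiplier $\varphi_\mu$ that agrees with it on the frequency annulus. Its commutator with $Y^\pm$ has norm $O(\mu^{-1/2})$ by Lemma \ref{lem:mult}(ii). We obtain
\begin{equation}\label{eq:quasi}
Y^\pm h-b^\pm\to0,\qquad\sum_\pm\rho^\pm Y^\pm b^\pm+a_0\mu^{-1}|D|h\to0\qquad\text{in }L^2 .
\end{equation}
Call $(h,b^\pm)$ a \emph{quasimode} if it is an $L^2$-bounded sequence in $W^{1,2}$ with frequencies in the annulus, satisfies \eqref{eq:quasi}, and tends to zero in $L^2(\R^3\setminus Q_\delta)$ for every $\delta>0$. For a quasimode, integration by parts gives
\begin{equation}\label{eq:bh}
\sum_\pm\rho^\pm\|b^\pm\|^2=-\sum_\pm\rho^\pm\langle Y^\pm b^\pm,h\rangle+o(1)\le4|a_0|\norm h^2+o(1).
\end{equation}
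Since $\|W^\pm\|=\|b^\pm\|+o(1)$, the norm of $h$ stays bounded away from zero.

\proofpart2{Localization in frequency}
Along a subsequence, the measures $\mu^2\big(\int|\hat h(t,\mu\xi)|^2\dd t\big)\dd\xi$ converge weakly to a nonzero measure on $\{1/4\le|\xi|\le4\}$. Fix $\xi_0$ in its support.

Let $w:=V^+-V^-$. By \eqref{eq:quasi}, $\mu^{-1/2}w\cdot\nabla h$ is bounded, so $\mu^{-1}w\cdot\nabla h\to0$. Since $h$ concentrates at the origin, $(w-w(0))h\to0$. Lemma \ref{lem:mult}(i) then gives $\mu^{-1}w(0)\cdot\nabla h\to0$. Therefore
\[
w(0)\cdot\xi_0=0 .
\]
The vector $Z_0:=(X^+V^--X^-V^+)(0)$ is the horizontal part of $\bm Z(m)$, and $\bm w(m)=(w(0),0)$. Set
\[
c:=a_0|\xi_0|,\qquad\beta_0:=\sqrt{\rho^+\rho^-}\,\xi_0\cdot Z_0 .
\]
If $w(0)\ne0$, then $|\beta_0|=\sqrt{\rho^+\rho^-}\,|\ell||\xi_0|$. By \eqref{eq:a0} and nonresonance, either $c<0$, or $\beta_0\ne0$ and $c\notin\Lambda(\beta_0)$. In both cases there is $d_0>0$ such that
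\begin{equation}\label{eq:gap}
\dist(c,\Lambda(\beta))\ge d_0\qquad\text{whenever }\big||\beta|-|\beta_0|\big|\le d_0 .
\end{equation}

Let $\kappa\in(0,1)$. Choose a smooth $\varphi$ supported in $\{|\xi-\xi_0|<\kappa\}$ with $\varphi(\xi_0)=1$. By Lemma \ref{lem:mult}(ii)--(iii), $\varphi_\mu(h,b^\pm)$ is again a quasimode, and $\norm{\varphi_\mu h}$ has a positive limit. We pass to this quasimode and normalize it by $\norm h=1$. By \eqref{eq:bh}, $\|b^\pm\|\le C+o(1)$. Here and below $C$ is independent of $\kappa$. For $f\in\{h,b^+,b^-\}$ we now have
\begin{equation}\label{eq:narrow}
\|(\mu^{-1}\nabla-\ii\xi_0)f\|\le\kappa\norm f,\qquad\|(\mu^{-1}|D|-|\xi_0|)f\|\le\kappa\norm f .
\end{equation}

\proofpart3{Localization in space-time}
Write $\yy=(t,x)$. Take a real $\theta\in C_c^\infty(\R^3)$ with $\sum_{n\in\mathbb Z^3}\theta(\yy-n)^2=1$, and set
\[
\varrho:=(\kappa\mu)^{-1/2},\qquad\yy_n:=\varrho n,\qquad\theta_n(\yy):=\theta\big((\yy-\yy_n)/\varrho\big).
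\]
Choose $\delta>0$ so small that $|\mathrm dV^\pm(\yy)-\mathrm dV^\pm(0)|\le\kappa$ for $|\yy|\le2\delta$. For $|\yy_n|\le\delta$ define
\[
Y_n^\pm:=\mu^{-1/2}\big(\partial_t+V^\pm(\yy_n)\cdot\nabla\big)+\ii\mu^{1/2}\,\xi_0\cdot\mathrm dV^\pm(0)(\yy-\yy_n).
\]
Omitting the signs, we have the identity
\begin{align*}
\theta_nYf-Y_n(\theta_nf)={}&\mu^{1/2}\theta_n\big(V-V(\yy_n)\big)\cdot(\mu^{-1}\nabla-\ii\xi_0)f\\
&+\ii\mu^{1/2}\theta_n\,\xi_0\cdot\big(V-V(\yy_n)-\mathrm dV(0)(\yy-\yy_n)\big)f\\
&-\mu^{-1/2}\big(\partial_t\theta_n+V(\yy_n)\cdot\nabla\theta_n\big)f .
\end{align*}
Let $f\in\{h,b^+,b^-\}$ and let $\mu$ be large. In $\ell^2_nL^2$, the first two terms are bounded by $C\mu^{1/2}\varrho\kappa\norm f$, by \eqref{eq:narrow} and the choice of $\delta$. The third is bounded by $C\mu^{-1/2}\varrho^{-1}\norm f$. Both bounds equal $C\kappa^{1/2}\norm f$. Together with \eqref{eq:quasi} and \eqref{eq:narrow}, this gives
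\begin{equation}\label{eq:pieces}
\sum_{|\yy_n|\le\delta}\Big(\sum_\pm\|Y_n^\pm(\theta_nh)-\theta_nb^\pm\|^2+\Big\|\sum_\pm\rho^\pm Y_n^\pm(\theta_nb^\pm)+c\,\theta_nh\Big\|^2\Big)\le C\kappa+o(1).
\end{equation}

\proofpart4{Conclusion}
The operators $P_n^\pm:=-\ii\sqrt{\rho^\pm}\,Y_n^\pm$ have the form required in Lemma \ref{lem:model}. Moreover
\[
[Y_n^+,Y_n^-]=\ii\,\xi_0\cdot\Big(\mathrm dV^-(0)\big(1,V^+(\yy_n)\big)-\mathrm dV^+(0)\big(1,V^-(\yy_n)\big)\Big)=\ii\big(\xi_0\cdot Z_0+O(\delta)\big),
\]
so that $[P_n^+,P_n^-]=\ii(-\beta_0+O(\delta))$. If $\delta$ is small enough, \eqref{eq:gap} applies. We use Lemma \ref{lem:model} for the functions $\theta_nh$ and $-\ii\sqrt{\rho^\pm}\,\theta_nb^\pm$, and sum over $n$. By \eqref{eq:pieces} and the concentration of $h$ at the origin,
\[
1+o(1)=\sum_{|\yy_n|\le\delta}\norm{\theta_nh}^2\le C\kappa+o(1).
\]
This is a contradiction when $\kappa$ is small.
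\end{proof}

\subsection{The bootstrap}

We flatten the interface. On $\cC_r:=Q_r\times(0,r)$ we set
\[
\bm U^\pm(t,x,y):=\bm u^\pm(t,x,\eta\pm y),\qquad\Phi:=(\eta,\bm U^+,\bm U^-),\qquad\nb:=(\nabla,\partial_y),
\]
where $\eta$ is regarded as a function independent of $y$.

\begin{prop}[Smoothness]\label{prop:smooth}
For some $r>0$, all derivatives of $\Phi$ and of $\partial_t\Phi$ with respect to $(x,y)$ are bounded on $\cC_r$.
\end{prop}

\begin{proof}
Fix extensions of $V^\pm$ from $Q_{r_*/2}$, and let $\delta_0$ be given by Proposition \ref{prop:sub}. Let $r_1\le\min(\delta_0,r_*/2)$, to be chosen below. Consider the statement
\[
(\mathrm P_s)\qquad\zeta\eta\in H^{s+1/2}\quad\text{and}\quad\zeta\bm v^\pm\in H^s\qquad\text{for all }\zeta\in C_c^\infty(Q_{r_1}).
\]
It holds for $s=1/2$. Assume that it holds for some $s\ge1/2$. Given $\zeta\in C_c^\infty(Q_{r_1})$, choose $r<r_1$ with $\supp\zeta\subset Q_r$ and truncate as in Theorem \ref{thm:cde}. Theorem \ref{thm:reduction} is then available.

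Let $\varphi$ be supported in $\{1/4\le|\xi|\le4\}$ and equal to $1$ near $\{1/2\le|\xi|\le2\}$. We apply \eqref{eq:sub} to $\varphi_\mu(\zeta\eta_j,\zeta W_j^\pm,\zeta B_j^\pm)$. The $W^{1,2}$ norms of $\eta_j,W_j,B_j$ grow at most polynomially in $\mu$. By Lemma \ref{lem:mult}(iv), we may therefore remove $\varphi_\mu$ from the resulting inequality with an error $O(\mu^{-N})$. The last term in \eqref{eq:sub} then vanishes, and only the values of $V^\pm$ on $\supp\zeta$ enter. The terms
\[
(X\zeta)\eta_j,\qquad[R\varphi_\mu,\zeta]B_j,\qquad\mu^{-1/2}(X\zeta)W_j,\qquad\mu^{-1/2}\eta_j\nabla\zeta
\]
are all $O(\mu^{-s-1/2})$. Theorem \ref{thm:reduction} now gives, for large $j$,
\[
E_j\le C_1\omega E_j+C\mu^{-s-\varepsilon},
\]
where $C_1$ depends only on $C_0$ and on the constant in \eqref{eq:sub}. We fix $r_1$, independently of $s$ and $\zeta$, so that $\omega\le1$ and $C_1\omega\le1/2$. Then $E_j\lesssim\mu^{-s-\varepsilon}$. Summing the series $\zeta\eta=\sum_j\zeta\eta_j$ and $\zeta\bm v=\sum_j\zeta\bm v_j$ with Lemma \ref{lem:mult}(iv), we obtain $(\mathrm P_{s+\varepsilon/2})$. Hence $(\mathrm P_s)$ holds for every $s$.

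On $\R^3$ one has $\|f\|_{L^\infty}\lesssim\norm f^{2/5}\|\nabla_{t,x}f\|_{L^\infty}^{3/5}$. Applied to the dyadic blocks of $\zeta\eta$ and $\zeta\bm v^\pm$, this shows that all $x$-derivatives of $\eta$ and $\bm v^\pm$ are locally bounded in $Q_{r_1}$. The components of $\bm u^\pm(t,\cdot)$ are harmonic. Local Schauder estimates for the Dirichlet problem thus bound all $(x,y)$-derivatives of $\Phi$ near the origin, uniformly in $t$.

Finally, let $\Phi^{(n)}$ be the difference quotient of $\Phi$ in time with step $2^{-n}$. Since $\Phi\in C^{1,\alpha}$, the difference $\Phi^{(n+1)}-\Phi^{(n)}$ is $O(2^{-n\alpha})$ in $L^\infty$. It is also $O(2^n)$ in $C^N_{x,y}$ for every $N$. By interpolation, these differences are summable in every $C^N_{x,y}$, uniformly in $t$. This proves the assertion for $\partial_t\Phi=\lim\Phi^{(n)}$.
\end{proof}

\section{Gevrey estimates and proof of Theorem \ref{thm:main}}\label{sec:gevrey}

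\subsection{The flattened system and two linear estimates}

For a vector field $\bm U=(U',U_3)$ set
\[
\nabla^\pm:=(\nabla\mp\nabla\eta\,\partial_y,\pm\partial_y),\qquad L^\pm\bm U:=(\nabla^\pm\cdot\bm U,\nabla^\pm\times\bm U),\qquad\Pi\bm U:=U'+U_3\nabla\eta .
\]
Let $L_0^\pm$ denote $L^\pm$ for $\eta=0$. Near the origin we have $L^\pm\bm U^\pm=0$ for $y>0$, and on $y=0$
\begin{equation}\label{eq:bdry}
\partial_t\eta=\bm\nu\cdot\bm U^\pm,\qquad\jump{\rho\,\Pi(X\bm U-\bm g)}=0,\qquad\bm\nu\cdot X^+\jump{\bm U}=\bm\nu\cdot(\jump V\cdot\nabla)\bm U^+ .
\end{equation}
The first two equations are \eqref{eq:kin} and \eqref{eq:mom}. The third follows by applying $X^+$ to $\bm\nu\cdot\jump{\bm U}=0$, since $X^+\partial_i\eta=\bm\nu\cdot\partial_i\bm U^+$.

We write $\norm\cdot_\Omega$ for the norm of $L^2(\R^3\times(0,\infty))$. The norms $\norm\cdot$ and $\norm\cdot_s$ of a function of $(t,x,y)$ refer to its trace on $y=0$. Recall that $\norm f_{1/2}\lesssim\|\nb f\|_\Omega$ if $f$ vanishes for $y\ge1$.

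\begin{lemma}\label{lem:linear}
There is $r_2\in(0,1)$ such that, for Lipschitz functions $h(t,x)$ and $\dot{\bm U}^\pm(t,x,y)$ vanishing outside $Q_{r_2}$ and $Q_{r_2}\times[0,r_2)$ respectively,
\begin{align}
\norm{\nabla h}+\sum_\pm\|\nb\dot{\bm U}^\pm\|_\Omega&\lesssim\sum_\pm\Big(\|L^\pm\dot{\bm U}^\pm\|_\Omega+\|X^\pm h-\bm\nu\cdot\dot{\bm U}^\pm\|_{1/2}\Big)\notag\\
&\qquad+\|\jump{\rho\,\Pi X\dot{\bm U}}+\fa\nabla h\|,\label{eq:S}\\
\sum_\pm\|\nb\dot{\bm U}^\pm\|_\Omega&\lesssim\sum_\pm\|L^\pm\dot{\bm U}^\pm\|_\Omega+\|\bm\nu\cdot\jump{\dot{\bm U}}\|_{1/2}+\|\Pi\jump{\rho\dot{\bm U}}\|_{1/2}.\label{eq:T}
\end{align}
Estimate \eqref{eq:T} requires no regularity in time.
\end{lemma}

\begin{proof}
All constants in this proof are independent of $r_2$, provided $r_2$ is small. Integration by parts gives
\begin{equation}\label{eq:divcurl}
\|\nb\dot{\bm U}^\pm\|_\Omega^2=\|L_0^\pm\dot{\bm U}^\pm\|_\Omega^2\pm2\int_{y=0}\dot U_3^\pm\dive(\dot U^\pm)' .
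\end{equation}
Let $G^\pm$ be the Fourier transform in $x$ of $(\dot U^\pm)'\pm R\dot U_3^\pm$. A direct computation shows that $|(\partial_y-|\xi|)G^\pm|$ is bounded by a constant times the modulus of the Fourier transform of $L_0^\pm\dot{\bm U}^\pm$. Integrating against $e^{-y|\xi|}$ and using the Cauchy--Schwarz inequality, we get
\begin{equation}\label{eq:riesz}
\big\||D|^{1/2}\big((\dot U^\pm)'\pm R\dot U_3^\pm\big)\big\|\lesssim\|L_0^\pm\dot{\bm U}^\pm\|_\Omega .
\end{equation}
By Proposition \ref{prop:smooth}, $\nabla\eta$ is Lipschitz, so $|\nabla\eta|\lesssim r_2$ on $Q_{r_2}$. Also $|\fa-a_0|\lesssim r_2^\alpha$ there. The trace and Poincar\'e inequalities yield
\begin{equation}\label{eq:small}
\begin{aligned}
\|(L-L_0)\dot{\bm U}\|_\Omega+\|\nabla\eta\otimes\dot{\bm U}\|_{1/2}+\|\dot{\bm U}\|&\lesssim r_2^{1/2}\|\nb\dot{\bm U}\|_\Omega,\\
\norm h_{1/2}+\norm{(\fa-a_0)\nabla h}&\lesssim r_2^\alpha\norm{\nabla h}.
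\end{aligned}
\end{equation}

To prove \eqref{eq:T}, multiply \eqref{eq:divcurl} by $\rho^\pm$ and add. The boundary terms combine into
\[
-2\int_{y=0}\Big(\jump{\dot U_3}\,\rho^-\dive(\dot U^-)'+\dot U_3^+\dive\jump{\rho\dot U'}\Big).
\]
The trace inequality gives \eqref{eq:T} for $\eta=0$, and \eqref{eq:small} allows us to absorb the difference.

To prove \eqref{eq:S}, extend $V^\pm$ from a neighbourhood of the origin to $C^1_c$ fields with bounded $x$-derivatives of all orders. Use Proposition \ref{prop:sub} for these extensions, and take $r_2\le\delta_0/2$. On $y=0$ put $W:=\Pi\dot{\bm U}$ and $b:=\bm\nu\cdot\dot{\bm U}$. Apply \eqref{eq:sub} to $\Delta_j(h,W,b)$, multiply by $\mu^{1/2}$ and take the $\ell^2$ norm over $j\ge j_0$. We control the commutators by \eqref{eq:comm} and the tails by Lemma \ref{lem:mult}(iii). With sums over the signs understood, the result is
\begin{align*}
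\norm{\nabla h}+\norm{(W,b)}_{1/2}\lesssim{}&\norm{Xh-b}_{1/2}+\||D|^{1/2}(W^\pm\pm Rb^\pm)\|\\
&+\norm{\jump{\rho XW}+a_0\nabla h}+\norm h_{1/2}+\norm{(W,b)}.
\end{align*}
Here $XW=\Pi X\dot{\bm U}+\dot U_3X\nabla\eta$, and $(W,b)-\dot{\bm U}$ is linear in $\nabla\eta\otimes\dot{\bm U}$. By \eqref{eq:divcurl}, $\|\nb\dot{\bm U}\|_\Omega\lesssim\|L_0\dot{\bm U}\|_\Omega+\|\dot{\bm U}\|_{1/2}$. Combining these facts with \eqref{eq:riesz}, and absorbing the terms in \eqref{eq:small}, we obtain \eqref{eq:S}.
\end{proof}

\subsection{The recursion}

We decrease $r_2$ so that Proposition \ref{prop:smooth} holds on $\cC_{r_2}$; it will be decreased once more in Part 2 below. In this subsection $\partial^\gamma$ is a derivative in $(t,x)$ that contains at most one time derivative. For $r_2/2\le r\le r_2$ let
\[
M_k(r):=1+\max_{|\gamma|\le k}\|\nb\partial^\gamma\Phi\|_{L^2(\cC_r)}<\infty .
\]
We use Sobolev's inequality separately in $t$, $y$ and $x$. If $f$ is an $x$-derivative of $\Phi$ of order at most $k$, it gives, on $\cC_r$,
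\begin{equation}\label{eq:sob}
\|f\|_{L^\infty}+\|\partial_tf\|_{L^2_tL^\infty_{x,y}}+\|\partial_yf\|_{L^2_yL^\infty_{t,x}}+\|\partial_t\partial_yf\|_{L^2}\lesssim M_{k+3}(r).
\end{equation}
From now on, implicit constants are independent of $k$, $r$ and $\delta$.

\begin{lemma}\label{lem:rec}
Let $k\ge40$, $r_2/2\le r-2\delta<r\le r_2$ and $\lambda:=k+\delta^{-1}$. Writing $M_l$ for $M_l(r)$, we have
\begin{equation}\label{eq:rec}
\begin{aligned}
M_k(r-2\delta)\lesssim\mathcal G:={}&\lambda\sqrt{M_kM_{k-1}}+\sum_{i=2}^{13}\lambda^iM_{k+1-i}\\
&+\lambda\sum\nolimits^*\frac{k!}{k_1!\,k_2!\,k_3!}M_{k_1+5}M_{k_2+5}M_{k_3+5},
\end{aligned}
\end{equation}
where $\sum^*$ runs over $k_1+k_2+k_3=k$ with $0\le k_1,k_2,k_3\le k-13$.
\end{lemma}

\begin{proof}
It suffices to estimate $\nb\partial^\gamma\Phi$ for $|\gamma|=k$.

\proofpart1{Leibniz remainders}
Every equation has the form $\mathcal P(\Psi)=0$, where $\mathcal P$ is a polynomial of degree at most three.
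\begin{itemize}
\item In the bulk equations, $\Psi=\nb\Phi$.
\item In \eqref{eq:bdry}, $\Psi=J:=(\Phi,\nabla\Phi,\partial_t\Phi)$, and each monomial contains at most one time derivative. We apply only $x$-derivatives to these equations.
\end{itemize}
In both cases $\|\partial^\gamma\Psi\|_{L^2(\cC_r)}\lesssim M_{|\gamma|}$. In the second case we also have $\|\nb\partial^\gamma J\|_{L^2(\cC_r)}\lesssim M_{|\gamma|+1}$. The trace on $y=0$ therefore satisfies
\begin{equation}\label{eq:trace}
\|\partial_x^\gamma J\|_{L^2(Q_r)}\lesssim\sqrt{M_kM_{k-1}}\qquad\text{for }|\gamma|\le k-1 .
\end{equation}

For $|\gamma|\in\{k-1,k\}$ we write
\begin{equation}\label{eq:leibniz}
\partial^\gamma\mathcal P(\Psi)=\mathrm d\mathcal P(\Psi)\partial^\gamma\Psi+\sum_i\gamma_i\,\partial_i\big[\mathrm d\mathcal P(\Psi)\big]\partial^{\gamma-e_i}\Psi+\cR_\gamma ,
\end{equation}
where no factor in $\cR_\gamma$ receives more than $|\gamma|-2$ derivatives. We claim that
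\begin{equation}\label{eq:rem}
\lambda\|\cR_\gamma\|_{L^2(\cC_r)}\lesssim\mathcal G,\qquad\text{and}\qquad\|\nb\cR_\gamma\|_{L^2(\cC_r)}\lesssim\mathcal G\quad\text{when }\Psi=J .
\end{equation}
Let $|\gamma|=k$. The terms in which the factors receive $k_1,k_2,k_3$ derivatives have total coefficient at most $Ck!/(k_1!k_2!k_3!)$. Suppose first that the largest $k_l$ equals $k-i$, with $2\le i\le12$. The other factors are then bounded, by Proposition \ref{prop:smooth}. The contribution to \eqref{eq:rem} is at most $Ck^i(\lambda M_{k-i}+M_{k-i+1})\lesssim\mathcal G$. Suppose next that all $k_l\le k-13$. Each product in $\cR_\gamma$, or in $\nb\cR_\gamma$ when $\Psi=J$, contains in total at most one $\partial_t$ and at most one $\partial_y$. Its $l$-th factor carries at most $k_l+2$ derivatives in $x$. By \eqref{eq:sob} and H\"older's inequality, its norm is at most $CM_{k_1+5}M_{k_2+5}M_{k_3+5}$. This proves \eqref{eq:rem} for $|\gamma|=k$. The bounds for $|\gamma|=k-1$ are smaller, since $M_l$ is nondecreasing in $l$.

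\proofpart2{Spatial derivatives}
Let $\partial^\gamma$ be an $x$-derivative of order $k$. Choose a cutoff $\theta=\zeta(t,x)\tilde\zeta(y)$ with values in $[0,1]$, equal to $1$ on $\cC_{r-\delta}$ and vanishing outside $Q_r\times[0,r)$, whose derivatives of order $i\le2$ are $O(\delta^{-i})$. We apply \eqref{eq:S} to
\[
h:=\zeta\partial^\gamma\eta,\qquad\dot{\bm U}^\pm:=\theta\partial^\gamma\bm U^\pm .
\]

In the bulk equation, the first term of \eqref{eq:leibniz} is $L\partial^\gamma\bm U$ plus a bounded multiple of $\nabla\partial^\gamma\eta$. Since $\theta$ vanishes for $y\ge r_2$,
\[
\|L\dot{\bm U}\|_\Omega\le C_2r_2^{1/2}\norm{\nabla h}+C\mathcal G,
\]
where $C_2$ depends only on a bound for $\partial_y\bm U$. We fix $r_2$ so small that the first term is absorbed in \eqref{eq:S}.

The kinematic equation gives
\[
Xh-\bm\nu\cdot\dot{\bm U}=(X\zeta)\partial^\gamma\eta-\zeta\sum_i\gamma_i\,\partial_iV\cdot\nabla\partial^{\gamma-e_i}\eta-\zeta\sum_i\gamma_i\,\partial_i\nabla\eta\cdot\partial^{\gamma-e_i}V-\zeta\cR_\gamma .
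\]
The first two terms on the right have $L^2$ norm at most $C\lambda M_{k-1}$ and $H^1$ norm at most $C(\lambda M_k+\lambda^2M_{k-1})$. By interpolation, their $H^{1/2}$ norm is at most $C\mathcal G$. For the last two terms we replace $\zeta$ by $\theta$ and use the trace inequality. This bounds them in $H^{1/2}$ by $C\lambda^2M_{k-1}$ and, thanks to \eqref{eq:rem}, by $C\mathcal G$.

In the second equation of \eqref{eq:bdry}, the first term of \eqref{eq:leibniz} is
\[
\jump{\rho\,\Pi X\partial^\gamma\bm U}+\fa\nabla\partial^\gamma\eta+\jump{\rho\,\Pi(\partial^\gamma V\cdot\nabla)\bm U}.
\]
Hence $\jump{\rho\,\Pi X\dot{\bm U}}+\fa\nabla h$ vanishes outside $Q_r$ and is bounded there by $C\lambda\sum_{|\gamma'|=k-1}|\partial_x^{\gamma'}J|+|\cR_\gamma|$. Its norm is at most $C\mathcal G$, by \eqref{eq:trace} and \eqref{eq:rem}. We conclude that
\begin{equation}\label{eq:space}
\|\nb\partial_x^\gamma\Phi\|_{L^2(\cC_{r-\delta})}\lesssim\mathcal G\qquad\text{for }|\gamma|\le k .
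\end{equation}

\proofpart3{One time derivative}
Apply an $x$-derivative of order $k$ to $\partial_t\eta=\bm\nu\cdot\bm U^+$. By \eqref{eq:trace}, \eqref{eq:rem} and \eqref{eq:space},
\begin{equation}\label{eq:etat}
\|\nabla\partial_t\partial_x^\gamma\eta\|_{L^2(Q_{r-\delta})}\lesssim\mathcal G\qquad\text{for }|\gamma|=k-1 .
\end{equation}
For such a $\gamma$, apply \eqref{eq:T} to $\dot{\bm U}^\pm:=\theta\partial_t\partial_x^\gamma\bm U^\pm$, where now $\theta=1$ on $\cC_{r-2\delta}$ and $\theta$ vanishes outside $Q_{r-\delta}\times[0,r-\delta)$. Formula \eqref{eq:leibniz} for the derivative $\partial_t\partial_x^\gamma$ of the bulk equation, together with \eqref{eq:rem} and \eqref{eq:etat}, gives $\|L\dot{\bm U}\|_\Omega\lesssim\mathcal G$.

Next, apply $\partial_x^\gamma$ to the last two equations in \eqref{eq:bdry}. This expresses $\Pi\jump{\rho\,\partial_t\partial_x^\gamma\bm U}$ and $\bm\nu\cdot\jump{\partial_t\partial_x^\gamma\bm U}$ as traces of sums of three kinds of terms:
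\begin{itemize}
\item multiples of $\partial_x^\gamma\Phi$ and $\nabla\partial_x^\gamma\Phi$;
\item multiples of $\gamma_i\,\partial_x^{\gamma-e_i}J$;
\item remainders $\cR_\gamma$.
\end{itemize}
The coefficients of the first two kinds, and their $(x,y)$-gradients, are bounded. By \eqref{eq:space} and \eqref{eq:rem}, each such term $f$ satisfies
\[
\norm{\theta f}_{1/2}\lesssim\|\nb f\|_{L^2(\cC_{r-\delta})}+\lambda\|f\|_{L^2(\cC_{r-\delta})}\lesssim\mathcal G .
\]
Thus \eqref{eq:T} gives $\|\nb\partial_t\partial_x^\gamma\bm U^\pm\|_{L^2(\cC_{r-2\delta})}\lesssim\mathcal G$. Together with \eqref{eq:space} and \eqref{eq:etat}, this proves \eqref{eq:rec}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $A\ge1$ and $0<d\le r_2/2$ set
\[
\mathfrak b_k(d):=\big((k-11)_+!\big)^2\big(A/d^2\big)^{(k-11)_+},\qquad\mathfrak m_k:=\sup_{0<d\le r_2/2}\frac{M_k(r_2-d)}{\mathfrak b_k(d)}<\infty .
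\]
Let $K:=M_{40}(r_2)$, so that $\mathfrak m_k\le K$ for $k\le40$. We show by induction that $\mathfrak m_k\le K$ for all $k$ if $A$ is large.

Let $k>40$, and assume the bound for all smaller indices. Apply Lemma \ref{lem:rec} with $\delta=d/(2k)$ and $r=r_2-d+2\delta$. Then $\lambda\le3k/d$. Since $(1-1/k)^{-2k}\le16$, we have $M_l(r)\le16\,\mathfrak m_l\mathfrak b_l(d)$ for $l\le k$. With constants independent of $A$ and $d$, it follows that
\begin{gather*}
\lambda\sqrt{M_kM_{k-1}}\lesssim\sqrt{K\mathfrak m_k/A}\;\mathfrak b_k,\\
\lambda^iM_{k+1-i}\lesssim K\Big(\frac kd\Big)^i\Big(\frac{d^2}{Ak^2}\Big)^{i-1}\mathfrak b_k\le\frac KA\,\mathfrak b_k\qquad(2\le i\le13).
\end{gather*}

Consider a term of $\sum^*$, ordered so that $k_1\ge k_2\ge k_3$. The product $\prod_l\mathfrak b_{k_l+5}$ contains $A/d^2$ to the power $\sum_l(k_l-6)_+$. This exponent is at most $k-12$: if $k_2\ge6$ this is clear, and otherwise it follows from $k_1\le k-13$. Since $k_1\ge k/3$, we have $(k_1-6)!/(k-11)!\lesssim k^5\,k_1!/k!$. Therefore
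\[
\frac{k!}{k_1!\,k_2!\,k_3!}\prod_l\mathfrak b_{k_l+5}\lesssim\frac{d^2}A\,k^{10}\,\frac{k_1!\,k_2!\,k_3!}{k!}\,\mathfrak b_k\lesssim\frac{d^2}{Ak^3}\,\mathfrak b_k .
\]
In the last step we used $13\le k_1\le k-13$, which makes the multinomial coefficient at least $\binom k{13}$. There are $O(k^2)$ terms, so the last part of $\mathcal G$ is at most $CK^3A^{-1}\mathfrak b_k$.

Taking the supremum over $d$, we obtain
\[
\mathfrak m_k\le C\sqrt{K\mathfrak m_k/A}+CK^3/A,\qquad\text{hence}\qquad\mathfrak m_k\le C'K^3/A .
\]
The choice $A=\max(1,C'K^2)$ closes the induction. By \eqref{eq:sob} with $r=r_2/2$,
\[
\|\partial_x^\gamma\Phi\|_{L^\infty(\cC_{r_2/2})}\lesssim K\,\mathfrak b_{|\gamma|+3}(r_2/2)\le C^{|\gamma|+1}(|\gamma|!)^2 .
\]
Restricting to $y=0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:KH}]
We have $D^+\bm u^-=D^-\bm u^-+\bm w\cdot\nabla_{\bm x}\bm u^-$ and $D^-\bm u^+=D^+\bm u^+-\bm w\cdot\nabla_{\bm x}\bm u^+$. With $\rho^\pm=\rho$, the Euler equations give
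\[
\bm Z=2\bm S\bm w+\frac a\rho\,\bm n .
\]
By \eqref{eq:kin}, $X^+B^--X^-B^+=[X^+,X^-]\eta=(X^+V^--X^-V^+)\cdot\nabla\eta$ in the sense of distributions. This says that $\bm Z\cdot\bm n=0$. Hence $a=-2\rho\,\bm n\cdot\bm S\bm w$ and $\ell=2\,\bm e\cdot\bm S\bm w$, so nonresonance is exactly \eqref{eq:KH}. The second assertion follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
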